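\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hcentering,vcentering,total={5.9in,8.2in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Tor}{Tor}

\title{Lens spaces of arbitrarily large surgery distance}
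\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is no bound on the number of integral Dehn surgeries needed to obtain a lens space from the $3$-sphere. More generally, for every $b$ we find lens spaces all of whose smooth oriented fillings have mod $2$ second Betti number larger than $b$, with no assumption on the intersection form. It follows that tight lens spaces have unbounded contact $(\pm1)$-surgery distance, that no closed simply connected $4$-manifold smoothly contains all lens spaces, and that two-bridge knots have unbounded smooth nonorientable $4$-genus.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Lickorish and Wallace, any two closed, oriented $3$-manifolds $M$ and $N$ are related by integral surgery along a link. The least number of components of such a link is their \emph{integral surgery distance} $s_\Z(M,N)$. Allowing rational coefficients gives a distance $s(M,N)$, and we write $s_\Z(M)$ and $s(M)$ for the distances from $S^3$. The theorem of Ding and Geiges~\cite{DG} leads in the same way to a distance $cs_{\pm1}$ between contact manifolds, which counts contact $(\pm1)$-surgeries. Kegel, Nonino and Yadav~\cite{KNY} proved that $s_\Z\le cs_{\pm1}\le s_\Z+5$. On a large scale the contact problem is therefore a smooth one, and they point out that the smooth problem is not understood even for lens spaces.

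The lens space $L(p,q)$ is obtained by a single rational surgery, and a continued fraction expansion of $p/q$ of length $m$ turns this into $m$ integral surgeries. Greene~\cite{Greene} determined the lens spaces with $s_\Z=1$. Golla and Kegel recently found the first examples with $s_\Z=3$ and asked whether $s_\Z$ is bounded on lens spaces, perhaps even by $3$~\cite[Question~1.4]{GK}. We show that it is not.

For even integers $m,a\ge2$ let $L_{m,a}=L(p,q)$, where
\[
\frac pq=a-\cfrac1{a-\cfrac1{\ddots-\cfrac1a}}\qquad(m\text{ entries}).
\]
The order $p$ is odd. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $b\ge0$ there is an $m_0$ with the following property. If $m\ge m_0$ is even, and $a$ is even and sufficiently large in terms of $m$, then every compact, oriented, smooth $4$-manifold $X$ with boundary $L_{m,a}$ satisfies
\[
\dim H_2(X;\F)>b.
\]
In particular, $s_\Z(L_{m,a})>b$.
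\end{theorem}

Unbounded lower bounds were known for definite fillings of lens spaces, by Donaldson's theorem~\cite{AMP}, and for spin fillings, by the $10/8$-theorem~\cite{AGL}. Golla and Kegel exclude indefinite fillings of rank $2$ by means of the linking form. No such topological argument can give Theorem~\ref{thm:main}, since Edmonds~\cite{Edmonds} showed that every lens space bounds a simply connected topological $4$-manifold with $b_2\le2$.

For homology spheres, unboundedness of $s_\Z$ and $s$ was recently proved by Daemi, Liu and Miller Eismeier~\cite{DLM}, using Fr{\o}yshov's invariant $q_3$~\cite{Froyshov}. This invariant is monotone under simply connected definite cobordisms. Lens spaces have such fillings of both signs, so it vanishes on every $L_{m,a}$, see~\cite[Remark~1.3]{GK}.

Theorem~\ref{thm:main} separates integral from rational surgery, in both the contact and the smooth setting.

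\begin{corollary}\label{cor:contact}
Let $b\ge0$.
\begin{enumerate}
\item There are infinitely many lens spaces such that any two of them, with arbitrary contact structures, have distance $cs_{\pm1}>b$ from each other and from the standard contact $3$-sphere.
\item There is an integral homology sphere $Y$ with $s(Y)\le3$ and $s_\Z(Y)>b$.
\end{enumerate}
\end{corollary}

In contrast to (1), every tight lens space arises from a single rational contact surgery on a Legendrian unknot~\cite{Giroux,Honda}, cf.~\cite{EKO}.

Every lens space has a locally flat embedding in $\#_2(\CP^2\#\overline{\CP}{}^2)$~\cite{Edmonds}. Smoothly this fails~\cite[Theorem~1.5]{GK}, and spin and definite targets were treated in~\cite{AGL,AMP}. We can now allow any intersection form.

\begin{corollary}\label{cor:embedding}
For every closed, oriented, smooth $4$-manifold $W$ with $b_1(W)=0$ there is a lens space that does not embed smoothly in $W$.
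\end{corollary}

Batson~\cite{Batson} proved that the smooth nonorientable $4$-genus of knots is unbounded, by an inequality that gives no information for alternating knots. Double branched covers yield the following.

\begin{corollary}\label{cor:genus}
For every $b\ge0$ there is a two-bridge knot that bounds no smooth surface $F\subset B^4$, orientable or not, with $\dim H_1(F;\F)\le b$.
\end{corollary}

To prove Theorem~\ref{thm:main}, we glue a filling $X$ to the positive definite plumbing $P$ bounded by $-L_{m,a}$. We then ask which families of $SU(3)$-bundles on $P$ extend over $Z=X\cup P$. Families on $P$ are classified by maps to $(\Omega SU(3))^m$. In Section~\ref{sec:classes} we construct cohomology classes $\gamma_j$ of this space, which vanish on every extendable family once $j>3\dim H_2(X;\F)$.

In Sections~\ref{sec:holonomy} and~\ref{sec:moduli} we use gauge theory to produce extendable families. For large $a$, one can approximately prescribe the holonomy of a connection along the spheres of $P$ with so little energy that no bubbling occurs. The resulting moduli space is a cycle of codimension $8b^+(X)$ in a finite-dimensional model of $(\Omega SU(3))^m$, and it is essential with respect to a finite group of symmetries. The Borsuk--Ulam theorem of Section~\ref{sec:BU} says that, for large $m$, the classes $\gamma_j$ with $j>3\dim H_2(X;\F)$ cannot all vanish on such a cycle.

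\begin{remark}
Several ingredients have well-known sources. Compactness at the low energies provided by lens spaces goes back to Fintushel--Stern~\cite{FS} and Furuta~\cite{Furuta90}, and holonomy perturbations go back to Donaldson~\cite{Don87}. Concentrating self-dual forms near surfaces of positive square is used, for example, by Strle~\cite{Strle}. Handling $b^+>0$ through a mod $2$ Euler class is the mechanism of~\cite{Don86,Froyshov,DLM}, and the passage to a Borsuk--Ulam problem is in the spirit of~\cite{Furuta01}. Lemma~\ref{lem:tor} is analogous to Margolis' theorem that there are no essential maps from $H\F$ to a finite spectrum~\cite{Margolis}.
\end{remark}

\subsection*{Conventions}
Manifolds are smooth unless stated otherwise, and $3$-manifolds are closed, connected and oriented. The lens space $L(p,q)$ is the $(-p/q)$-surgery on the unknot. Chains and (co)homology have coefficients in $\F$ unless others are indicated. We put $G=SU(3)$ and denote its Lie algebra by $\g$. Matrices carry the Frobenius norm, which induces a bi-invariant metric on $G$.

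We write $P=P_{m,a}$ for the linear plumbing of $m$ spheres $S_1,\dots,S_m$ of self-intersection $+a$, so that $\partial P=-L_{m,a}$. We fix a base point $o\in\partial P$ and join it to the spheres by arcs in $P$. This identifies $P$ up to homotopy with a wedge of $m$ two-spheres.

\section{Characteristic classes of families of bundles}\label{sec:classes}

This section contains the homotopy-theoretic obstruction. We need two classical computations, in which subscripts denote degrees.

\begin{lemma}[\cite{Bott,CLM}]\label{lem:classical}
\leavevmode
\begin{enumerate}
\item $H_*(\Omega G)=\F[z_2,z_4]$, where the generators come from the map $\CP^2\to\Omega G$ adjoint to the inclusion of the $5$-skeleton $\Sigma\CP^2\subset G$. Thus $z_2$ is primitive and $z_4$ has coproduct $z_4\otimes1+z_2\otimes z_2+1\otimes z_4$.
\item $H_*(\Omega^2S^5)=\F[\xi_3,\xi_7,\xi_{15},\dots]$ with primitive generators. The suspension map $\Omega S^4\to\Omega^2S^5$ identifies $H_*(\Omega S^4)$ with $\F[\xi_3]$.\qed
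\end{enumerate}
\end{lemma}

Let $\phi_j\in H^{3j}(\Omega^2S^5)$ be dual to $\xi_3^j$ in the monomial basis. Then
\begin{equation}\label{eq:divided}
\phi_i\phi_j=\binom{i+j}{i}\phi_{i+j},
\end{equation}
and loop multiplication pulls $\phi_j$ back to $\sum_i\phi_i\times\phi_{j-i}$.

A \emph{family} on a based space $Y$ is a homotopy class of maps $u\colon T\to\Map_*(Y,BG)$ from some parameter space $T$. Equivalently, it is a principal $G$-bundle on $T\times Y$ trivialised over the base point of $Y$. A family on a wedge of $m$ two-spheres is the same as a map $(u_1,\dots,u_m)\colon T\to(\Omega G)^m$ up to homotopy. If the bundles carry connections, then $u_i$ is given by the holonomies along a path of based loops that sweeps out the $i$-th sphere.

\begin{definition}
Let $u$ be a family on $Y$ and let $\sigma\in\pi_3(Y)$. We define $\Phi_j(u,\sigma)\in H^{3j}(T)$ as the pull-back of $\phi_j$ under
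\[
T\xrightarrow{\ u\ }\Map_*(Y,BG)\xrightarrow{\ \sigma^*\ }\Omega^3BG\simeq\Omega^2G\longrightarrow\Omega^2S^5,
\]
where the last map is induced by $g\mapsto ge_3$. We write $\Phi=1+\Phi_1+\Phi_2+\cdots$.
\end{definition}

These classes are natural in $T$ and $Y$. By the properties of the $\phi_j$ they satisfy
\begin{equation}\label{eq:exp}
\Phi(u,\sigma+\sigma')=\Phi(u,\sigma)\,\Phi(u,\sigma'),\qquad\Phi(u,\sigma)^2=1.
\end{equation}
The third homotopy group of a wedge of two-spheres is generated by the Hopf maps $\iota_i\circ\eta$ and the Whitehead products $[\iota_i,\iota_j]$. For $u,v\colon T\to\Omega G$ we therefore put
\[
\alpha(u)=\Phi(u,\eta),\qquad\beta(u,v)=\Phi\big((u,v),[\iota_1,\iota_2]\big).
\]
The Whitehead product on $\pi_2$ is symmetric and bilinear, and we have $(\iota_1+\iota_2)\circ\eta=\iota_1\circ\eta+\iota_2\circ\eta+[\iota_1,\iota_2]$. Hence $\beta$ is symmetric and
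\begin{equation}\label{eq:bilinear}
\beta(uu',v)=\beta(u,v)\,\beta(u',v),\qquad\alpha(uv)=\alpha(u)\,\alpha(v)\,\beta(u,v),
\end{equation}
where loops are multiplied pointwise. We also write $\alpha$ and $\beta$ for the universal classes on $\Omega G$ and $\Omega G\times\Omega G$.

\begin{lemma}\label{lem:nonzero}
The component of $\beta$ in $H^6(\Omega G\times\Omega G)$ is non-zero.
\end{lemma}

\begin{proof}
Under $\Omega BG\simeq G$ the Whitehead product becomes the Samelson product up to sign~\cite[Chapter~X]{Whitehead}, and signs do not matter by~\eqref{eq:exp}. So $\beta$ is induced by the map to $\Omega^2S^5$ that sends $(u,v)$ to
\[
(\tau,\tau')\longmapsto c\big(u(\tau),v(\tau')\big)e_3,\qquad\text{where }c(g,h)=(hg)^{-1}gh.
\]
We restrict it to $\CP^1\times\CP^2$. Here $\Sigma\CP^1=S^3$ is the stabiliser $SU(2)$ of $e_3$, and $h\mapsto he_3$ identifies $\Sigma\CP^2/S^3$ with $S^5$. On $S^3\times\Sigma\CP^2$ the map $c(g,h)e_3$ is constant outside the top cell, so it defines an element $\nu\in\pi_8(S^5)$. The restricted map is the collapse $\CP^1\times\CP^2\to S^6$ followed by the adjoint of $\nu$.

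The element $\nu$ is the difference class of the two maps $c(g,h)e_3$ and $e_3$ on the top cell $D^8$, which agree on $\partial D^8$. It does not change if we multiply both by the null-homotopic map $hg\colon D^8\to G$. This turns them into $ghe_3$ and $he_3$. So $\nu$ is the difference class of the maps $(g,x)\mapsto gx$ and $(g,x)\mapsto x$ from $S^3\times S^5$ to $S^5$. Up to sign, this is the image of $SU(2)\to SO(5)$ under the $J$-homomorphism, which is the suspension of the Hopf map $S^7\to S^4$.

The Hopf map has Hopf invariant one, so its adjoint $S^6\to\Omega S^4$ is non-zero in homology. By Lemma~\ref{lem:classical}, the fundamental class of $\CP^1\times\CP^2$ is sent to $\xi_3^2$.
\end{proof}

Let $\Lambda\subset H^*(\Omega G)$ be the annihilator of the ideal $(z_2^4,z_4^4)$. This is a Hopf ideal, so $\Lambda$ is a subalgebra. It vanishes in degrees above $18$.

\begin{lemma}\label{lem:finite}
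We have $\alpha\in\Lambda$ and $\beta\in\Lambda\otimes\Lambda$.
\end{lemma}

\begin{proof}
Squaring on $H^*(\Omega G)$ is dual to the ring endomorphism of $H_*(\Omega G)$ with $z_4\mapsto z_2$ and $z_2\mapsto0$. Hence every cohomology class of positive degree has vanishing fourth power.

View $\alpha$ and $\beta$ as a linear and a bilinear form on $H_*(\Omega G)$. By~\eqref{eq:bilinear}, the map $z\mapsto\beta(z,\cdot)$ is a ring homomorphism to $\prod_iH^i(\Omega G)$. If $z$ has positive degree, then $\beta(z,\cdot)$ has no constant term, and so $\beta(z^4,\cdot)=0$. By symmetry, $\beta\in\Lambda\otimes\Lambda$.

Now let $z$ be $z_2^4$ or $z_4^4$. Its coproduct involves only $1$, $z_2^4$ and $z_4^4$. The second identity in~\eqref{eq:bilinear} thus gives $\alpha(zz')=\alpha(z)\alpha(z')$ for all $z'$. But $\alpha(z)=0$, because the degrees $8$ and $16$ are not divisible by $3$.
\end{proof}

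\begin{lemma}\label{lem:small}
Let $X$ be a compact, connected $4$-manifold with connected, non-empty boundary. Suppose that $H_1(X)=0$ and $\dim H_2(X)=b$. Then $\Phi_j(u,\sigma)=0$ for all $j>6b$, all families $u$ on $X$ and all $\sigma\in\pi_3(X)$.
\end{lemma}

\begin{proof}
The conclusion holds with $X$ replaced by a wedge $W$ of $b$ two-spheres. Indeed, by~\eqref{eq:exp} and Lemma~\ref{lem:finite} the class $\Phi$ of the universal family lies in $\Lambda^{\otimes b}$, which vanishes above degree $18b$.

We have $H_3(X)\cong H^1(X,\partial X)=0$, so a basis of $H^2(X)$ lifts to integral classes. The manifold $X$ is homotopy equivalent to a $3$-complex, and $W$ is the $3$-skeleton of $(\CP^\infty)^b$. These classes therefore define a map $f\colon X\to W$ that is an isomorphism on mod $2$ homology. Its cone $C_f$ is a $4$-complex whose reduced integral cohomology is finite of odd order. Consider the fibration
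\[
\Map_*(C_f,BG)\longrightarrow\Map_*(W,BG)\longrightarrow\Map_*(X,BG).
\]
Since $BG$ is $3$-connected, the base and the total space are connected, and the fibre has $|H^4(C_f;\Z)|$ components. By obstruction theory, all homotopy groups of these components are finite of odd order, so the components are $\F$-acyclic. The second map is thus a mod $2$ homology equivalence followed by a covering of odd degree. In particular it is injective on cohomology, and the statement for $X$ follows from the one for $W$.
\end{proof}

Let $M_r=(\Omega G)^{2r}$, with coordinates $(x_1,y_1,\dots,x_r,y_r)$. Its cohomology is concentrated in even degrees, so we can write
\[
\prod_{l=1}^r\beta(x_l,y_l)=1+\gamma_1+\gamma_2+\cdots,\qquad\gamma_j\in H^{6j}(M_r).
\]
By~\eqref{eq:divided} and the congruence $\binom{2i+2j}{2i}\equiv\binom{i+j}{i}$, we have
\begin{equation}\label{eq:gamma}
\gamma_i\gamma_j=\binom{i+j}{i}\gamma_{i+j},\qquad\gamma_j=\sum_i\gamma_i\times\gamma_{j-i}\ \text{ on }M_{r+r'}=M_r\times M_{r'}.
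\end{equation}
For $m=2r$, define a homeomorphism $\Psi\colon M_r\to(\Omega G)^m$ by
\[
\Psi(x_1,y_1,\dots,x_r,y_r)=(x_1,\ y_1,\ x_1^{-1}x_2,\ y_2,\ \dots,\ x_{r-1}^{-1}x_r,\ y_r).
\]

\begin{proposition}\label{prop:obstruction}
Let $m=2r$ and $a$ be even. Let $X$ be a connected filling of $L_{m,a}$ with $H_1(X)=0$ and $\dim H_2(X)\le b$. If $\pi\colon T\to M_r$ is a map such that the family $\Psi\circ\pi$ on $P$ extends over $X\cup P$, then $\pi^*\gamma_j=0$ for all $j>3b$.
\end{proposition}

\begin{proof}
Let $\sigma\colon S^3\to\partial P$ be the universal covering. In $\pi_3(P)$ we write
\[
\sigma=\sum_ic_{ii}\,(\iota_i\circ\eta)+\sum_{i<j}c_{ij}[\iota_i,\iota_j].
\]
Up to sign, the $c_{ij}$ are the cup products in $P\cup_\sigma D^4$. This space maps to $P/\partial P$ with degree $p$. The cup product on $H^2(P/\partial P;\Q)\cong H^2(P;\Q)$ is given by the inverse of the intersection matrix $Q$ of $P$. Hence
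\[
c_{ij}=\pm p\,(Q^{-1})_{ij}=\pm d_{i-1}d_{m-j}\qquad(i\le j),
\]
where $d_l$ is the determinant of the intersection matrix of $P_{l,a}$, with $d_0=1$ and $d_m=p$. From $d_1=a$ and $d_{l+1}=ad_l-d_{l-1}$ we see that $d_l$ is odd exactly when $l$ is even. So $c_{ij}$ is odd exactly when $i$ is odd and $j$ is even.

For $u=\Psi\circ\pi$, formulas~\eqref{eq:exp} and~\eqref{eq:bilinear} now give
\[
\Phi(u,\sigma)=\prod_{l=1}^r\beta(u_1u_3\cdots u_{2l-1},u_{2l})=\sum_j\pi^*\gamma_j.
\]
This class depends only on the restriction of the family to $\partial P=\partial X$. We may therefore compute it in $X$ and apply Lemma~\ref{lem:small}.
\end{proof}

\section{A Borsuk--Ulam theorem for loop groups}\label{sec:BU}

Let $E\cong(\Z/2)^3$ be the group of automorphisms of $G$ generated by complex conjugation and by conjugation with diagonal matrices with entries $\pm1$. The complex $(3\times3)$-matrices fixed by $E$ are the real diagonal ones. In particular, $\g^E=0$. The group $E$ acts on $M_r$, and $\Psi$ is equivariant. It also acts freely on $\Sigma_n=(S^n)^3$, with quotient $B_n=(\mathbb{RP}^n)^3$.

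\begin{definition}
Let $K$ be a compact $E$-manifold with a fixed point $*$ in its interior. An \emph{$E$-cycle of codimension $d$} in $K\times\Sigma_n$ is a compact $E$-manifold $\cM$ of dimension $\dim(K\times\Sigma_n)-d$ with an equivariant map
\[
f\colon(\cM,\partial\cM)\longrightarrow(K\times\Sigma_n,\partial K\times\Sigma_n).
\]
We write $\pi\colon\cM\to K$ for the first component of $f$. The cycle is \emph{essential} if the class in $H^d((K\times\Sigma_n)/E)$ Poincar\'e dual to $\cM/E$ has non-zero restriction to $\{*\}\times B_n$.
\end{definition}

We use the usual finite-dimensional models of $M_r=\Omega(G^{2r})$, see~\cite[\S\S16--17]{Milnor}. Let $K_r\subset M_r$ be the space of broken geodesics of energy at most $c_r$, with respect to a sufficiently fine subdivision of $[0,1]$. We choose the $c_r>0$ to be regular values of the energy that increase to infinity, and we let each subdivision refine the previous one. Then $K_r$ is a compact $E$-manifold, and the constant loop $*$ is an interior fixed point. Adding constant loops gives inclusions $K_r\subset K_{r+1}$, and their union $K_\infty$ satisfies
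\[
V:=H_*(K_\infty)=\varinjlim H_*(M_r).
\]
The $\gamma_j$ define elements of the ring $\mathsf R=H^*(K_\infty)$, which acts on $V$ by the cap product. The aim of this section is the following result.

\begin{theorem}\label{thm:BU}
For every $b\ge0$ there is an $r_0$ such that the following holds for all $r,n\ge r_0$. If $\cM$ is an essential $E$-cycle of codimension at most $8b$ in $K_r\times\Sigma_n$, then $\pi^*\gamma_j\neq0$ in $H^*(\cM)$ for some $j>3b$.
\end{theorem}

We start with its algebraic part.

\begin{lemma}\label{lem:tor}
If a graded $\mathsf R$-module $\mathsf H$ is annihilated by all $\gamma_j$ with $j>3b$, then $\Tor_i^{\mathsf R}(\mathsf H,V)=0$ for all $i\ge0$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the divided power Hopf algebra with basis $\gamma_0=1,\gamma_1,\gamma_2,\dots$ and the structure maps~\eqref{eq:gamma}. It is the exterior algebra on the elements $\gamma_{2^i}$. The $\gamma_j$ with $j<2^J$ span a finite Hopf subalgebra $\Gamma_J$, whose socle is spanned by $\gamma_{2^J-1}$.

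We first show that $V$ is flat over $\Gamma_J$. By Lemma~\ref{lem:nonzero} there is a $z\in H_6(M_1)$ such that $\gamma_1\cap z$ is the point class. Let $z'\in H_*(M_{2^J-1})$ be the cross product of $2^J-1$ copies of $z$. By~\eqref{eq:gamma}, $\gamma_{2^J-1}\cap z'$ is the point class. So $\Gamma_Jz'$ is a free module that contains the point class, and
\[
H_*(M_r)\subset H_*(M_r)\otimes\Gamma_Jz'\subset H_*(M_{r+2^J-1}).
\]
The middle term is a free $\Gamma_J$-module, because over a Hopf algebra the tensor product of any module with a free module is free. Thus $V$ is an increasing union of free $\Gamma_J$-modules.

Let $\Gamma'\subset\Gamma$ be the subalgebra generated by the $\gamma_{2^i}$ with $2^i>3b$. Since $\Gamma_J$ is free over $\Gamma'\cap\Gamma_J$, the module $V$ is flat over all these subalgebras, and hence over their union $\Gamma'$. For the same reason it is flat over each $\F[\gamma_{2^i}]/(\gamma_{2^i}^2)$, so the kernel of $\gamma_{2^i}$ on $V$ equals its image. Any given element of $V$ lies in this kernel for large $i$, for degree reasons. It follows that $\F\otimes_{\Gamma'}V=0$, and so $\Tor_*^{\Gamma'}(\F,V)=0$.

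Let $F_*\to\F$ be a free $\Gamma'$-resolution with $F_0=\Gamma'$, and let $F'_*\to V$ be a free $\mathsf R$-resolution. We have shown that $F_*\otimes_{\Gamma'}F'_*$ is acyclic. It is a bounded below complex of free $\mathsf R$-modules, so it is contractible. Hence $(\mathsf H\otimes_{\Gamma'}F_*)\otimes_{\mathsf R}F'_*$ is acyclic. By the hypothesis on $\mathsf H$, the composition
\[
\mathsf H=\mathsf H\otimes_{\Gamma'}F_0\longrightarrow\mathsf H\otimes_{\Gamma'}F_*\longrightarrow\mathsf H\otimes_{\Gamma'}\F=\mathsf H
\]
is the identity. So $\mathsf H\otimes_{\mathsf R}F'_*$ is a direct summand of an acyclic complex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BU}]
Let $\mathsf A=C^*(K_\infty)$ be the singular cochain algebra. Consider, up to isomorphism, all pairs of a compact $E$-manifold $\cM$ and an equivariant map $\pi\colon\cM\to K_\infty$ with $\pi^*\gamma_j=0$ for every $j>3b$. Let
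\[
\mathsf N=\prod_{(\cM,\pi)}C^*(\cM)
\]
be the degreewise product. This is a right differential graded $\mathsf A$-module with a compatible $E$-action and an invariant cocycle $1$. Its cohomology satisfies the hypothesis of Lemma~\ref{lem:tor}.

Let $\mathsf D$ be a left differential graded $\mathsf A$-module with a compatible $E$-action, and fix a free $\F[E]$-resolution $\mathsf W_*\to\F$. We form the bar construction and its homotopy orbits,
\[
\mathsf B(\mathsf D)=\bigoplus_{i\ge0}\mathsf N\otimes\mathsf A^{\otimes i}\otimes\mathsf D,\qquad\mathsf T(\mathsf D)=\mathsf B(\mathsf D)\otimes_{\F[E]}\mathsf W_*.
\]
Here cochains have negative homological degree, and total complexes are formed with direct sums. The filtrations by $i$ and by the degree in $\mathsf W_*$ are bounded below and exhaustive, so their spectral sequences converge. In particular, $\mathsf B$ and $\mathsf T$ preserve quasi-isomorphisms. They also commute with direct limits.

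Take $\mathsf D=C_*(K_\infty\times\Sigma_\infty)$, on which $\mathsf A$ acts by the cap product. The second page of the spectral sequence of $\mathsf B(\mathsf D)$ is $\Tor^{\mathsf R}_*(H(\mathsf N),V)=0$. So $\mathsf B(\mathsf D)$ is acyclic, and hence so is $\mathsf T(\mathsf D)$.

Sending a chain $c$ in $\{*\}\times\Sigma_n$ to $1\otimes c$ induces maps
\[
\iota_{r,n}\colon H_*(B_n)=H_*\big(C_*(\Sigma_n)\otimes_{\F[E]}\mathsf W_*\big)\longrightarrow H_*\big(\mathsf T(C_*(K_r\times\Sigma_n))\big),
\]
which are compatible with increasing $r$ and $n$. The direct limit of the targets is zero. In degrees at most $8b$, the source is finite and independent of $n\ge8b$. So there is an $r_0$ such that $\iota_{r,n}$ vanishes in these degrees for all $r,n\ge r_0$.

Now let $r,n\ge r_0$, and let $f\colon\cM\to Y=K_r\times\Sigma_n$ be an $E$-cycle of codimension $d\le8b$ with $\pi^*\gamma_j=0$ for all $j>3b$. We have to show that it is not essential. Choose relative fundamental cycles of $Y/E$ and $\cM/E$, and let $[Y]$ and $[\cM]$ be their transfers. Then
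\[
\cap\,[Y]\colon C^*(Y,\partial Y)\longrightarrow C_{\dim Y-*}(Y)
\]
is an equivariant quasi-isomorphism of $\mathsf A$-modules. Define a linear form on $\mathsf B(C^*(Y,\partial Y))$ by
\[
v\otimes w\longmapsto\big\langle v_{\cM}\cup f^*w,[\cM]\big\rangle
\]
on the summand $i=0$ and by zero on the others. Here $v_\cM$ is the component of $v\in\mathsf N$ at $(\cM,\pi)$. This form is $E$-invariant and vanishes on boundaries. Combined with the augmentation of $\mathsf W_*$ and the quasi-isomorphism above, it gives a linear form $\theta$ on $H_d(\mathsf T(C_*(Y)))$.

Let $c\in H_d(B_n)$. We can write its image in $H_d(Y/E)$ as the projection of $w\cap[Y]$, where $w$ is the image in the coinvariants of a cycle in $C^*(Y,\partial Y)\otimes_{\F[E]}\mathsf W_*$. The sum of the translates of $w$ descends to a cocycle $\bar w$ on $(Y/E,\partial Y/E)$, which is Poincar\'e dual to $c$. Writing $\bar f$ for the map of quotients, we get
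\[
\theta(\iota_{r,n}(c))=\langle f^*w,[\cM]\rangle=\langle\bar f^*\bar w,[\cM/E]\rangle.
\]
This is the intersection number of $c$ with $\cM/E$. It vanishes for every $c$ because $\iota_{r,n}(c)=0$, so the cycle is not essential.
\end{proof}

\section{Holonomy along spheres of large self-intersection}\label{sec:holonomy}

In this section we write down a perturbed anti-self-duality equation whose solutions have approximately prescribed holonomy along the spheres $S_i$. We fix $m$ and a number $\ell\ge1$. Let $Z$ be a closed, connected, oriented $4$-manifold containing $P=P_{m,a}$, where $a$ is large. \emph{All constants $C$, and those implicit in $O(\cdot)$, depend only on $m$ and $\ell$, and not on $a$ or $Z$.}

\subsection*{The metric}
On $\R^2\times\C$ we use coordinates $(x,y,w)$, with $w=|w|e^{2\pi i\vartheta}$ and $t=\pi|w|^2$. The form $\psi=d\vartheta-x\,dy$ defines a connection on this line bundle over $\R^2$, with Euler form $dx\wedge dy$. Our \emph{model} is $\R^2\times\C$ with the orientation $dx\wedge dy\wedge dt\wedge d\vartheta$ and the connection metric
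\[
dx^2+dy^2+(d|w|)^2+(2\pi|w|)^2\psi^2.
\]
Let $h(t)$ be the product of $e^{-t}$ with a non-increasing cut-off function that equals $1$ near $0$ and is supported in $[0,\pi R^2)$. The form
\[
\omega=-d(h\psi)=h\,dx\wedge dy-h'\,dt\wedge\psi
\]
is smooth and closed, and it is supported in $\R^2\times D_R$, where $D_R=\{|w|\le R\}$. The metric and $\omega$ are invariant under the maps $(x,y,w)\mapsto(x+x_0,y+y_0,e^{2\pi ix_0y}w)$.

The self-dual and anti-self-dual parts of $\omega$ are
\[
\omega^\pm=\tfrac12(h\mp h')(dx\wedge dy\pm dt\wedge\psi).
\]
The integral of $|\omega^\pm|^2$ over $[0,1]^2\times D_R$ is thus $c_\pm=\frac12\int(h\mp h')^2dt$, and $c_+-c_-=h(0)^2=1$. By cutting off far enough out, we fix $h$ and $R$ so that
\begin{equation}\label{eq:cminus}
\ell\sqrt{m\,c_-}\le\tfrac1{100}.
\end{equation}

Let $k$ be the largest even integer with $k^2\le a$, so that $a-k^2\le5k$. We build a sphere $S$ from the square $[0,k]^2$ by the identifications
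\[
(0,y)\sim(k,y),\qquad(x,0)\sim(k-x,0),\qquad(x,k)\sim(k-x,k).
\]
The images of the $k^2$ unit squares are called \emph{cells}, and those in $[0,k]\times[j,j+1]$ form \emph{row} $j$. The flat metric has four cone points of angle $\pi$. We smooth it on the discs of radius $1/10$ around them, in a fixed rotationally symmetric way that preserves the total area.

To the area form we add $a-k^2$ translates of a fixed bump form of integral one. Each is supported in the interior of a cell of row $0$, with at most five in each cell. The result is the Euler form of a connection on the Hermitian line bundle of degree $a$ over $S$, and we give this bundle the connection metric.

We obtain $P$ by plumbing $m$ copies of the disc bundle of radius $R+2$. Each plumbing takes place over the interiors of a cell in the top row of $S_i$ and a cell in the bottom row of $S_{i+1}$. There we use radial trivialisations and a fixed gluing map, and we combine the two metrics with fixed cut-off functions. Finally, we extend the metric arbitrarily to $Z$.

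For each sphere, the pull-back of its disc bundle to $\R\times[1,k-1]$ is isometric to the corresponding part of the model. We fix such an isometry, given by an isomorphism of bundles with connection. We call the rows $2\le j\le k-3$ \emph{regular}. To each of them belongs a \emph{strip}
\[
T_j=[0,k]\times[j,j+1]\times D_R,
\]
which we regard as a subset of the model together with a map to $Z$. The interiors of the strips of all $m$ spheres are embedded and pairwise disjoint.

To each cell $c$ we assign a compact set $Q_c$ and a closed $4$-ball $U_c\subset P$ that contains $Q_c$ in its interior. If $c=[i,i+1]\times[j,j+1]$ lies in a regular row, then
\[
Q_c=[i-\tfrac14,i+\tfrac54]\times[j,j+1]\times D_R.
\]
Otherwise $Q_c$ is the cell $c$ itself, in the zero section. Our construction uses only finitely many local pictures. So we can arrange that the pairs $(U_c,Q_c)$ belong to a finite list of isometry types independent of $a$, and that each point lies in at most $C$ of the balls $U_c$.

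\subsection*{The equation}
We use connections $A$ of Sobolev class $L^6_1$ on the trivial $G$-bundle over $Z$, and gauge transformations $f$ of class $L^6_2$, acting by $A\mapsto f^{-1}Af+f^{-1}df$. Such connections are continuous. The holonomy $\hol_A(\lambda)$ along a path $\lambda$ is the final value of the solution of $g'=gA(\lambda')$ with $g(0)=1$. It is multiplicative under concatenation, and $f$ changes it to $f(\lambda(0))^{-1}\hol_A(\lambda)f(\lambda(1))$.

We let the arc from $o$ to $S_i$ end at $(0,0,0)$. For a point $z=(x,y,w)$ in a strip of $S_i$, let $\lambda_z$ be this arc followed by the straight segments to $(0,y,0)$, $(x,y,0)$ and $(x,y,w)$. For $y\in[0,k]$, let $\rho_i(y)\in G$ be the holonomy along the based loop that follows the arc, goes up to $(0,y)\in S_i$, runs horizontally to $(k,y)\sim(0,y)$, and returns to $o$ the way it came. These loops sweep out $S_i$, and $\rho_i(0)=\rho_i(k)=1$. So the loops $\tau\mapsto\rho_i(k\tau)$ classify the restriction to $P$ of a family of bundles with connection.

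Let $g=(g_1,\dots,g_m)$ be $\ell$-Lipschitz paths $[0,1]\to G$ that start at $1$. Put
\[
\zeta_{ij}=\log\Big(g_i\big(\tfrac{j+1}k\big)\,g_i\big(\tfrac jk\big)^{-1}\Big)\in\g,\qquad\text{so that }|\zeta_{ij}|\le\ell/k.
\]
We define a bounded $\g$-valued self-dual form $\Theta(A,g)$ on $Z$ by
\[
\Theta(A,g)(z)=-\frac1{c_+k}\,\hol_A(\lambda_z)^{-1}\,\zeta_{ij}\,\hol_A(\lambda_z)\;\omega^+(z)
\]
in the interior of the strip $T_j$ of $S_i$, and by zero elsewhere. The equation
\begin{equation}\label{eq:main}
F_A^+=\Theta(A,g)
\end{equation}
is invariant under gauge transformations with $f(o)=1$.

\begin{proposition}\label{prop:estimate}
If $a$ is sufficiently large in terms of $m$ and $\ell$, then every solution of~\eqref{eq:main} satisfies $\|F_A\|_{L^2(Z)}\le\sqrt{2m}\,\ell/k$ and
\[
|\rho_i(k\tau)-g_i(\tau)|\le\tfrac1{50}\qquad\text{for all }i\text{ and all }\tau\in[0,1].
\]
\end{proposition}

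For the proof we need a standard consequence of Uhlenbeck's gauge fixing theorem.

\begin{lemma}\label{lem:gauge}
Let $U$ be a closed, oriented $4$-ball with a Riemannian metric, and let $Q$ be a compact subset of its interior. There are $\epsilon_0,C_0>0$ such that every $L^6_1$-connection $A$ on $U$ with
\[
\epsilon:=\|F_A\|_{L^2(U)}+\|F_A^+\|_{L^\infty(U)}\le\epsilon_0
\]
is gauge equivalent near $Q$ to an $L^6_1$-connection $A'$ with $\|A'\|_{C^0(Q)}+\|F_{A'}\|_{L^6(Q)}\le C_0\epsilon$. The same constants work for all $C^1$-close metrics.
\end{lemma}

\begin{proof}
By~\cite[Theorem~1.3]{Uhlenbeck}, there is a gauge equivalent $L^3_1$-connection $A'$ with $d^*A'=0$ for the Euclidean metric and $\|A'\|_{L^2_1}\lesssim\epsilon$. The operator $d^*\oplus d^+$ is elliptic, and $d^+A'=F^+_{A'}-(A'\wedge A')^+$. So for a cut-off function $\chi$ that equals $1$ near $Q$,
\[
\|\chi A'\|_{L^3_1}\lesssim\|F^+_{A'}\|_{L^3}+\|A'\|_{L^4}\|\chi A'\|_{L^{12}}+\|A'\|_{L^3}.
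\]
Since $L^2_1\subset L^4$ and $L^3_1\subset L^{12}$, the middle term can be absorbed for small $\epsilon$. This gives $\|\chi A'\|_{L^{12}}\lesssim\epsilon$. Then $d^+A'$ has $L^6$-norm $\lesssim\epsilon$ near $Q$. Interior regularity gives the same bound for $A'$ in $L^6_1\subset C^0$ on a smaller neighbourhood.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
There are fewer than $mk$ strips, and $|\omega^+|^2$ has integral $c_+k$ over each. The bundle is trivial, so the Chern--Weil formula and $c_+\ge1$ give
\begin{equation}\label{eq:energy}
\|F_A^-\|_{L^2}=\|F_A^+\|_{L^2}\le\frac{\sqrt m\,\ell}k,\qquad\|F_A^+\|_{L^\infty}\le\frac C{k^2}.
\end{equation}
This proves the first assertion. We now fix one of the spheres and drop the index $i$.

For a cell $c$ put $\epsilon_c=\|F_A\|_{L^2(U_c)}+\|F_A^+\|_{L^\infty(U_c)}$. There are $k^2$ cells and the $U_c$ have bounded overlap, so $\sum_c\epsilon_c^2\le Ck^{-2}$. Let $\delta_j$ be the sum of the $\epsilon_c$ over row $j$, and let $\delta'_j$ be their sum over the first two and the last two cells of that row. The Cauchy--Schwarz inequality gives
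\begin{equation}\label{eq:delta}
\sum_j\delta_j^2\le Ck^{-1},\qquad\sum_j\delta_j'\le Ck^{-1/2}.
\end{equation}
In particular, $\delta_j\le Ck^{-1/2}$ for every $j$.

For large $k$, Lemma~\ref{lem:gauge} provides a gauge on each $Q_c$ in which the connection form is bounded by $C\epsilon_c$. Let $y\le y'$ lie in $[j,j+1]$. Cutting the rectangle $[0,k]\times[y,y']$ along the cells writes $\rho(y')\rho(y)^{-1}$ as a product of $k$ factors. Each is conjugate to the holonomy around a rectangle in a single cell $c$, and so lies within $C\epsilon_c$ of $1$. Hence in every row
\begin{equation}\label{eq:row}
|\rho(y')-\rho(y)|\le C\delta_j\le Ck^{-1/2}.
\end{equation}

To compare distant rows we average over the fibre. For an integer $2\le y\le k-2$ and $w\in D_R$, define $\rho(y,w)$ in the same way as $\rho(y)$, but with the horizontal segment replaced by the polygonal path through $(0,y,0)$, $(0,y,w)$, $(k,y,w)$ and $(k,y,0)$. Using the probability measure $d\mu=-h'(t)\,dt\,d\vartheta$ on $D_R$, we define the matrix
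\[
\bar\rho(y)=\int_{D_R}\rho(y,w)\,d\mu(w).
\]

\begin{claim}
For a regular row $j$ we have $\bar\rho(y)=\rho(y)+O(\delta_j)$ for $y\in\{j,j+1\}$, and
\[
\big|\bar\rho(j+1)-\exp(\zeta_j)\,\bar\rho(j)\big|\le\int_{T_j}|F_A^-|\,|\omega^-|+C\big(\delta_j^2+\delta_j'+k^{-2}\big).
\]
\end{claim}

\begin{proof}[Proof of the claim]
We first patch the local gauges along the strip, whose two ends are not identified. Only consecutive blocks $Q_c$ and $Q_{c'}$ overlap, and their transition function has derivative at most $C(\epsilon_c+\epsilon_{c'})$. Changing the gauges by constants, from left to right, we make each transition function equal to $1$ at some point. It is then of the form $\exp\chi$ with $\|\chi\|_{C^1}\le C(\epsilon_c+\epsilon_{c'})$, and we patch by cutting off $\chi$.

This gives a gauge transformation $f$ on $T_j$. Over each cell, the new connection form $\tilde A$ is bounded by $C$ times the sum of the $\epsilon_c$ for that cell and its neighbours in the row. After multiplying $f$ by a constant we have $\hol_A(\lambda_z)f(z)=1$ at $z=(0,j,0)$. Then
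\begin{equation}\label{eq:transport}
\hol_A(\lambda_z)f(z)=1+O(\delta_j)\qquad\text{for all }z\in T_j.
\end{equation}

Let $y\in\{j,j+1\}$, and let $\sigma$ be the polygonal path with vertices
\[
(0,j,0),\quad(0,y,0),\quad(0,y,w),\quad(k,y,w),\quad(k,y,0),\quad(k,j,0).
\]
Then $\rho(y,w)=\hol_{\tilde A}(\sigma)\,q_j$, where $q_j=f(k,j,0)^{-1}f(0,j,0)\in G$ is independent of $y$ and $w$. The integral of $|\tilde A|$ is $O(\delta_j)$ along the long side of $\sigma$ and $O(\delta_j')$ along the others. In particular, $\rho(y,w)=q_j+O(\delta_j)$, which proves the first statement. Expanding the holonomy to first order gives
\begin{equation}\label{eq:expansion}
\bar\rho(y)=\big(1+I(y)\big)q_j+O(\delta_j^2+\delta_j'),
\end{equation}
where
\[
I(y)=\int_{D_R}\int_0^k\tilde A_{(x,y,w)}(\partial_x)\,dx\,d\mu(w).
\]

Now apply Stokes' theorem to $\tilde A\wedge\omega$ on $T_j$. The form $\omega$ vanishes on the face $|w|=R$, and on the faces $y=j$ and $y=j+1$ it restricts to $-h'\,dt\wedge d\vartheta$. The faces $x=0$ and $x=k$ contribute $O(\delta_j')$. The integral of $\tilde A\wedge\tilde A\wedge\omega$ is $O(\delta_j^2)$. Therefore
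\[
I(j+1)-I(j)=-\int_{T_j}F_{\tilde A}^+\wedge\omega^+-\int_{T_j}F_{\tilde A}^-\wedge\omega^-+O(\delta_j^2+\delta_j').
\]
By~\eqref{eq:main} and~\eqref{eq:transport}, the first term on the right equals $\zeta_j+O(\delta_j/k)$. We insert this into~\eqref{eq:expansion}. The claim follows because $q_j$ is unitary and
\[
\bar\rho(j)+\zeta_jq_j=\exp(\zeta_j)\,\bar\rho(j)+O(\delta_j/k+k^{-2}),
\]
while $\delta_j/k\le\delta_j^2+k^{-2}$.
\end{proof}

We have $g(\frac{j+1}k)=\exp(\zeta_j)\,g(\frac jk)$, and multiplication by $\exp(\zeta_j)$ preserves the norm. So the errors in the claim accumulate additively. Moreover, $\bar\rho(2)-g(\frac2k)=O(k^{-1/2})$ by~\eqref{eq:row} and the claim. The $L^2$-norm of $\omega^-$ over all strips of our sphere is at most $k\sqrt{c_-}$. With~\eqref{eq:energy}, \eqref{eq:delta} and~\eqref{eq:cminus} we obtain
\[
\big|\bar\rho(j)-g(\tfrac jk)\big|\le\frac{\sqrt m\,\ell}k\cdot k\sqrt{c_-}+Ck^{-1/2}\le\frac1{100}+Ck^{-1/2}
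\]
for $2\le j\le k-2$. By the first statement of the claim, \eqref{eq:row} and the Lipschitz bound on $g$, the same estimate holds for $|\rho(k\tau)-g(\tau)|$ and all $\tau$, with a larger $C$. It remains to take $k$ large.
\end{proof}

\section{Moduli spaces and extensions of families}\label{sec:moduli}

We now let $g$ vary and use the solutions of~\eqref{eq:main} to extend families from $P$ to $Z$.

\begin{theorem}\label{thm:extension}
Let $K$ be a compact $E$-manifold with an interior fixed point $*$, and let $u\colon K\to(\Omega G)^m$ be an equivariant map that sends $*$ to the constant loops. Suppose that the loops $u_i(\kappa)$ are uniformly Lipschitz and that $u_i(\kappa)(\tau)$ is smooth in $\kappa$ for each $\tau$.

Then there is an $a_0$ with the following property. Let $a\ge a_0$, and let $Z$ be a closed, connected, oriented $4$-manifold with $H_1(Z)=0$ that contains $P_{m,a}$. For all large $n$ there is an essential $E$-cycle $\cM$ of codimension $8(b^+(Z)-m)$ in $K\times\Sigma_n$ such that the family $u\circ\pi$ on $P_{m,a}$ extends over $Z$.
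\end{theorem}

Let $\Delta\subset\g^m$ be the open set where all $|v_i|<1/10$. For $(\kappa,v)\in K\times\Delta$ we consider the paths
\[
g_i(\kappa,v)(\tau)=\exp(\tau v_i)\,u_i(\kappa)(\tau).
\]
They have a common Lipschitz constant $\ell\ge1$, and we apply Section~\ref{sec:holonomy} with this $\ell$.

Let $\cB$ be the space of $L^6_1$-connections on $Z\times G$ modulo gauge transformations with $f(o)=1$. These act freely, and $\cB$ is a Banach manifold, cf.~\cite[Section~5.1]{DK}. It admits smooth bump functions, because the sixth power of the $L^6$-norm is a polynomial. The formula
\[
\mathfrak s([A],\kappa,v)=F_A^+-\Theta\big(A,g(\kappa,v)\big)
\]
defines an $E$-equivariant section of a Banach bundle over $\cB\times K\times\Delta$, with fibre the $\g$-valued self-dual forms of class $L^6$.

Holonomy is given by a convergent power series in $A\in C^0$. So $\Theta$ is a smooth map from $C^0\times K\times\Delta$ to $L^\infty$, and its derivative is compact on $L^6_1$. Hence $\mathfrak s$ is smooth and Fredholm. Since $b_1(Z)=0$ and $\dim G=8$, its index is
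\begin{equation}\label{eq:index}
\dim K+8m-8b^+(Z).
\end{equation}

\begin{lemma}\label{lem:compact}
If $a$ is sufficiently large in terms of $m$ and $\ell$, then $\mathfrak s^{-1}(0)$ is compact, and on it
\begin{equation}\label{eq:close}
\max_{i,\tau}|\rho_i(k\tau)-u_i(\kappa)(\tau)|<\tfrac1{10}.
\end{equation}
\end{lemma}

\begin{proof}
At a zero of $\mathfrak s$, Proposition~\ref{prop:estimate} with $\tau=1$ gives $|\exp(v_i)-1|\le1/50$, and so $|v_i|\le1/25$. Thus $v$ stays in a compact subset of $\Delta$, and~\eqref{eq:close} follows from the same proposition.

Cover $Z$ by the half-size balls of finitely many geodesic balls, so small that they are close to the Euclidean unit ball after rescaling. Rescaling preserves $\|F_A\|_{L^2}$ and decreases $\|F_A^+\|_{L^\infty}$. By~\eqref{eq:energy}, Lemma~\ref{lem:gauge} therefore applies to these balls once $k$ exceeds a bound that is independent of $Z$. So $\|F_A\|_{L^6(Z)}$ is bounded on $\mathfrak s^{-1}(0)$, by a constant that may depend on $Z$.

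Take a sequence of zeros $([A_\nu],\kappa_\nu,v_\nu)$. By~\cite[Theorem~1.5]{Uhlenbeck}, after passing to a subsequence and applying gauge transformations, which we can normalise at $o$, the $A_\nu$ converge weakly in $L^6_1$ to some $A$. Then they converge uniformly. We may assume that $(\kappa_\nu,v_\nu)$ converges too. The equation shows that $d^+A_\nu\to d^+A$ in $L^6$.

Define $\chi_\nu\colon Z\to\g$ by $\chi_\nu(o)=0$ and $d^*(A_\nu-A+d\chi_\nu)=0$. By ellipticity, $A_\nu+d\chi_\nu\to A$ in $L^6_1$. Also $\chi_\nu\to0$ weakly in $L^6_2$, and hence strongly in $C^1$. So the transform of $A_\nu$ by $\exp\chi_\nu$ differs from $A_\nu+d\chi_\nu$ by a term that tends to zero in $L^6_1$. Thus $[A_\nu]\to[A]$ in $\cB$.
\end{proof}

We recall how a smooth Fredholm section $\mathfrak s$ with compact zero set defines a cycle, cf.~\cite{Smale}. Choose finitely many smooth sections $\mathfrak t_1,\dots,\mathfrak t_N$ that span the cokernel of the derivative at every zero. Near $\mathfrak s^{-1}(0)\times\{0\}$, the pairs $(x,c)$ with $\mathfrak s(x)=\sum c_i\mathfrak t_i(x)$ form a finite-dimensional manifold. In a relatively compact neighbourhood, the level set of a small regular value $c\in\R^N$ is a compact manifold whose dimension is the index. It lies as close to $\mathfrak s^{-1}(0)$ as we wish. Its unoriented bordism class does not depend on the choices, and it is invariant under homotopies through Fredholm sections whose zeros stay in a compact set.

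\begin{proof}[Proof of Theorem~\ref{thm:extension}]
We apply this construction to the section induced by $\mathfrak s$ over the free quotient
\[
(\cB\times K\times\Delta\times\Sigma_n)/E.
\]
We make the choices so that they also work for the restrictions to $\partial K$ and to $\{*\}$. Let $\cM\subset\cB\times K\times\Delta\times\Sigma_n$ be the preimage of the resulting manifold. By~\eqref{eq:index}, it is an $E$-cycle of codimension $d=8(b^+(Z)-m)$ in $K\times\Sigma_n$.

The universal bundle over $\cB\times Z$ gives a family on $Z$ with parameter space $\cM$. Its restriction to $P$ is classified by the loops $\tau\mapsto\rho_i(k\tau)$. We may assume that the open condition~\eqref{eq:close} holds on $\cM$. Shortest geodesics in $G$ then give a homotopy from this classifying map to $u\circ\pi$. So $u\circ\pi$ extends over $Z$.

It remains to show that $\cM$ is essential. Let $\mathfrak s_*$ be the restriction of $\mathfrak s$ to $\cB\times\{*\}\times\Delta$. Its cycle in $(\cB\times\Delta\times\Sigma_n)/E$ maps to $B_n$, with Poincar\'e dual $e(\mathfrak s_*)\in H^d(B_n)$. By transversality, this is the restriction to $\{*\}\times B_n$ of the class dual to $\cM/E$. We have to prove that $e(\mathfrak s_*)\ne0$.

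Let $W_0$ be the real orthogonal complement of the real diagonal matrices among all complex $(3\times3)$-matrices, and let $\mathrm{pr}$ be the projection onto it. Choose smooth based loops $\sigma_1,\dots,\sigma_l$ that generate $\pi_1(Z)$. We obtain an equivariant map
\[
\mathfrak h([A],v)=\big(v,\ \mathrm{pr}\hol_A(\sigma_1),\ \dots,\ \mathrm{pr}\hol_A(\sigma_l)\big)\in W:=\g^m\oplus W_0^l.
\]
Scaling $\mathfrak h$ to zero is a homotopy whose zeros stay in $\mathfrak s_*^{-1}(0)$. Therefore
\[
e(\mathfrak s_*\oplus\mathfrak h)=e(\mathfrak s_*)\,e(W),
\]
where $e(W)$ is the mod $2$ Euler class of the bundle over $B_n$ associated with $W$.

At a zero of $\mathfrak s_*\oplus\mathfrak h$ we have $v=0$. The paths $g_i$ are then constant, so $F_A^+=0$ and $A$ is flat. Its holonomy group consists of real diagonal matrices in $G$, which form a group $(\Z/2)^2$. Since $H_1(Z)=0$, the holonomy is trivial. So the only zero is the trivial connection with $v=0$.

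This point is fixed by $E$. The derivative there is injective, because its kernel is contained in $H^1(Z;\R)\otimes\g=0$. Replacing the section by its linearisation in an equivariant chart, we get $e(\mathfrak s_*\oplus\mathfrak h)=e(W')$, where $W'$ is the cokernel of the derivative.

Since $\g^E=0$ and $W_0^E=0$, the target of the derivative has no invariant vectors, and neither has $W'$. So $W'$ is a sum of non-trivial real characters of $E$, and $e(W')$ is a product of non-zero linear forms in
\[
H^*(B_n)=\F[t_1,t_2,t_3]/(t_1^{n+1},t_2^{n+1},t_3^{n+1}).
\]
It is non-zero for $n\ge\dim W'$, and then $e(\mathfrak s_*)\neq0$.
\end{proof}

\section{Surgery distances of lens spaces}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r_0$ from Theorem~\ref{thm:BU} and put $m_0=2r_0$. Let $m=2r\ge m_0$. The map $u=\Psi|_{K_r}$ satisfies the hypotheses of Theorem~\ref{thm:extension}. Let $a$ be even and at least the resulting $a_0$.

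Suppose that $L_{m,a}$ has an oriented filling $X$ with $\dim H_2(X)\le b$. We may assume that $X$ is connected. Its boundary is a mod $2$ homology sphere, so
\[
\chi(X)=1-2\dim H_1(X)+\dim H_2(X).
\]
Surgery on a circle that is non-zero in $H_1(X)$ lowers $\dim H_1(X)$ by one and raises $\chi(X)$ by two. It therefore preserves $\dim H_2(X)$, and we may assume that $H_1(X)=0$.

The closed manifold $Z=X\cup P$ has $H_1(Z)=0$. Since $P$ is positive definite, $b^+(Z)-m=b^+(X)\le b$. For large $n$, Theorem~\ref{thm:extension} gives an essential $E$-cycle $\cM$ of codimension at most $8b$ in $K_r\times\Sigma_n$ such that $\Psi\circ\pi$ extends over $Z$. By Proposition~\ref{prop:obstruction}, $\pi^*\gamma_j=0$ for all $j>3b$. This contradicts Theorem~\ref{thm:BU}.

Finally, the trace of an integral surgery on a link with $l$ components is a filling with $\dim H_2=l$. Hence $s_\Z(L_{m,a})>b$.
\end{proof}

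\begin{proof}[Proof of Corollary~\ref{cor:contact}]
For (1), use Theorem~\ref{thm:main} to choose lens spaces $L_1,L_2,\dots$ with $s_\Z(L_1)>b$ and $s_\Z(L_{i+1})>s_\Z(L_i)+b$. The statement follows from the triangle inequality and $cs_{\pm1}\ge s_\Z$.

For (2) we use the arithmetic argument of~\cite{Edmonds}. Choose $L(p,q)$ with $p$ odd and $s_\Z(L(p,q))>b+2$. By Dirichlet's theorem there is an integer $n$ such that $N=pn+q$ is a prime congruent to $3$ modulo $4$. One of $\pm p$ is then a non-zero square modulo $N$, so there are integers $l$ and $c$ with $pl^2-Nc=\pm1$.

Take a link $J_1\cup J_2\cup J_3$ with $J_1$ unknotted and with linking numbers $\mathrm{lk}(J_1,J_2)=1$, $\mathrm{lk}(J_2,J_3)=l$ and $\mathrm{lk}(J_1,J_3)=0$. Surgery with coefficients $-p/q$, $n$ and $c$ yields a manifold $Y$ with $|H_1(Y;\Z)|=|pl^2-Nc|=1$. We have $s(Y)\le3$ and $s_\Z(L(p,q),Y)\le2$, so $s_\Z(Y)>b$.
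\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:embedding}]
Since $b_1(W)=0$, an embedded $L_{m,a}$ bounds a submanifold $X\subset W$. As $H_2(L_{m,a})=0$, the Mayer--Vietoris sequence shows that $H_2(X)$ injects into $H_2(W)$. Now apply Theorem~\ref{thm:main} with $b=\dim H_2(W)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
Since $p$ is odd, $L_{m,a}$ is the double branched cover of a two-bridge knot. If this knot bounds $F\subset B^4$, then the double cover $X$ of $B^4$ branched along $F$ is an oriented filling of $L_{m,a}$. The transfer sequence
\[
0\longrightarrow C_*(B^4,F)\longrightarrow C_*(X)\longrightarrow C_*(B^4)\longrightarrow0
\]
of simplicial chains gives $H_2(X)\cong H_2(B^4,F)\cong H_1(F)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
The number $m_0$ comes from a direct limit in the proof of Theorem~\ref{thm:BU}, and we have not made it explicit. The plumbing shows that $s_\Z(L_{m,a})\le m$. We do not know whether $s_\Z(L_{m,a})$ grows linearly in $m$ when $a$ is large.
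\end{remark}

\begin{thebibliography}{DLME26}

\bibitem[AGL17]{AGL} P.~Aceto, M.~Golla and K.~Larson, \emph{Embedding 3-manifolds in spin 4-manifolds}, J. Topol. \textbf{10} (2017), 301--323.

\bibitem[AMP22]{AMP} P.~Aceto, D.~McCoy and J.~Park, \emph{Definite fillings of lens spaces}, arXiv:2208.02586.

\bibitem[Bat14]{Batson} J.~Batson, \emph{Nonorientable slice genus can be arbitrarily large}, Math. Res. Lett. \textbf{21} (2014), 423--436.

\bibitem[Bot58]{Bott} R.~Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. \textbf{5} (1958), 35--61.

\bibitem[CLM76]{CLM} F.~R.~Cohen, T.~J.~Lada and J.~P.~May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[DLME26]{DLM} A.~Daemi, X.~Liu and M.~Miller Eismeier, \emph{Instantons, indefinite 4-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem[DG04]{DG} F.~Ding and H.~Geiges, \emph{A Legendrian surgery presentation of contact 3-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{136} (2004), 583--598.

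\bibitem[Don86]{Don86} S.~K.~Donaldson, \emph{Connections, cohomology and the intersection forms of 4-manifolds}, J. Differential Geom. \textbf{24} (1986), 275--341.

\bibitem[Don87]{Don87} S.~K.~Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem[DK90]{DK} S.~K.~Donaldson and P.~B.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[Edm05]{Edmonds} A.~L.~Edmonds, \emph{Homology lens spaces in topological 4-manifolds}, Illinois J. Math. \textbf{49} (2005), 827--837.

\bibitem[EKO22]{EKO} J.~Etnyre, M.~Kegel and S.~Onaran, \emph{Contact surgery numbers}, arXiv:2201.00157.

\bibitem[FS85]{FS} R.~Fintushel and R.~J.~Stern, \emph{Pseudofree orbifolds}, Ann. of Math. \textbf{122} (1985), 335--364.

\bibitem[Fr{\o}23]{Froyshov} K.~A.~Fr{\o}yshov, \emph{Mod 2 instanton homology and 4-manifolds with boundary}, arXiv:2307.01950.

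\bibitem[Fur90]{Furuta90} M.~Furuta, \emph{Homology cobordism group of homology 3-spheres}, Invent. Math. \textbf{100} (1990), 339--355.

\bibitem[Fur01]{Furuta01} M.~Furuta, \emph{Monopole equation and the $11/8$-conjecture}, Math. Res. Lett. \textbf{8} (2001), 279--291.

\bibitem[Gir00]{Giroux} E.~Giroux, \emph{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. \textbf{141} (2000), 615--689.

\bibitem[GK26]{GK} M.~Golla and M.~Kegel, \emph{Lens spaces that cannot be obtained by two integral surgeries}, arXiv:2610.16431.

\bibitem[Gre13]{Greene} J.~E.~Greene, \emph{The lens space realization problem}, Ann. of Math. \textbf{177} (2013), 449--511.

\bibitem[Hon00]{Honda} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000), 309--368.

\bibitem[KNY25]{KNY} M.~Kegel, I.~Nonino and M.~Yadav, \emph{Contact surgery distance}, arXiv:2512.14904.

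\bibitem[Mar74]{Margolis} H.~R.~Margolis, \emph{Eilenberg--Mac Lane spectra}, Proc. Amer. Math. Soc. \textbf{43} (1974), 409--415.

\bibitem[Mil63]{Milnor} J.~Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

\bibitem[Sma65]{Smale} S.~Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. \textbf{87} (1965), 861--866.

\bibitem[Str03]{Strle} S.~Strle, \emph{Bounds on genus and geometric intersections from cylindrical end moduli spaces}, J. Differential Geom. \textbf{65} (2003), 469--511.

\bibitem[Uhl82]{Uhlenbeck} K.~K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem[Whi78]{Whitehead} G.~W.~Whitehead, \emph{Elements of homotopy theory}, Graduate Texts in Math. 61, Springer, 1978.

\end{thebibliography}

\end{document}
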